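\documentclass[12pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\allowdisplaybreaks

\begin{document}
\title{Sharp asymptotics for $p_c$ in range-$R$ bond percolation in four, five and six dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the leading correction to the critical probability of range-$R$ bond percolation in $d=4,5,6$. If $V$ is the degree, then $p_cV-1=\frac{9}{2\pi^2}R^{-4}\log R+O(R^{-4})$ in $d=4$. In $d=5$ and $d=6$, the random walk formula obtained by van der Hofstad and Sakai for $d>6$ still holds, with errors $O(R^{-10}\log R)$ and $O(R^{-12})$. This proves the conjectures of Perkins--Zheng and van der Hofstad--Sakai, for which Hong had obtained lower bounds. We follow the susceptibility through the subcritical phase for as long as the triangle diagram is small, and then reach the supercritical phase by sprinkling.
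\end{abstract}

\section{Introduction and the main result}

Fix $d\ge2$ and $R\in\N$, and join $x,y\in\Z^d$ by an edge whenever $0<\|x-y\|_\infty\le R$. (Dividing by $R$ gives the fine lattice used in \cite{FP16,Hong21,Hong23}.) Every vertex has
\[V=V(R)=(2R+1)^d-1\]
neighbours. In range-$R$, or spread-out \cite{HS90}, bond percolation, the edges are open independently with probability $p$. We study the threshold $p_c=p_c(R)$ for the existence of an infinite open cluster as $R\to\infty$.

Penrose \cite{Pen93} proved that $p_cV\to1$. The rate depends on the dimension. Let $D$ be the uniform distribution on the neighbours of $0$, and set
\begin{equation}\label{eSigma}
\Sigma_R=D^{*2}(0)+\frac12\sum_{n\ge3}(n+1)D^{*n}(0).
\end{equation}
For $d>6$, van der Hofstad and Sakai \cite{HS05} showed by the lace expansion that
\begin{equation}\label{eHS}
p_cV-1=\Sigma_R+O(R^{-2d}).
\end{equation}
The series converges as soon as $d\ge5$, and they conjectured that \eqref{eHS} holds in $d=5,6$ with an error $o(R^{-d})$. Equivalently, $R^d(p_cV-1)$ should converge to
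\[
\widetilde b_d=2^{-d}\,\P(U_1\in[-1,1]^d)+2^{-d}\sum_{k\ge2}\frac{k+2}{2}\,\P(U_k\in[-1,1]^d),
\]
where $U_k$ is a sum of $k$ independent uniform points of $[-1,1]^d$. In $d=4$, Perkins and Zheng conjectured that $p_cV-1\sim\frac{9}{2\pi^2}R^{-4}\log R$ (see \cite{Hong23}). In $d=2,3$, the order of $p_cV-1$ is $R^{1-d}$, by the lower bound of Frei and Perkins \cite{FP16} and the upper bound of Hong \cite{Hong21}.

The closest earlier work is Hong \cite{Hong23}. By comparing an SIR epidemic with a self-avoiding branching random walk, he proved the lower bound in the Perkins--Zheng conjecture. For $d=5,6$ he proved
\[
\liminf_{R\to\infty}R^d(p_cV-1)\ge b_d:=2^{-d}\sum_{k\ge1}\Big\lfloor\frac{k+2}{2}\Big\rfloor\P(U_k\in[-1,1]^d),
\]
a constant strictly smaller than $\widetilde b_d$. A scaling limit for a related continuous-time epidemic is in \cite{Hong23b}. We know of no earlier upper bound of the right order in these three dimensions. Our result settles both conjectures, with error terms.

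\begin{theorem}\label{t0}
As $R\to\infty$,
\begin{equation}\label{emain}
p_cV-1=
\begin{dcases}
\frac{9}{2\pi^2}\frac{\log R}{R^4}+O(R^{-4}),& d=4,\\
\Sigma_R+O(R^{-10}\log R),& d=5,\\
\Sigma_R+O(R^{-12}),& d=6.
\end{dcases}
\end{equation}
In particular, $R^d(p_cV-1)\to\widetilde b_d$ in $d=5,6$.
\end{theorem}

\begin{remark}
(a) The argument works in every dimension $d\ge2$. It gives new proofs of \eqref{eHS} for $d>6$ and of the bound $p_cV-1\le CR^{1-d}$ of \cite{Hong21} for $d=2,3$; see Remark \ref{rother}.

(b) We do not prove that $R^{d-1}(p_cV-1)$ converges in $d=2,3$, where the limit is expected to be the critical value of the measure-valued epidemic of \cite{LPZ14}. Nor do we decide whether the logarithm in the error for $d=5$ is necessary.
\end{remark}

Several ingredients of the proof are borrowed. The differential inequalities go back to Aizenman and Newman \cite{AN84}. Their pointwise form \eqref{eJ}, together with second moments of the function $H$ there, is used by Duminil-Copin, Markar, Panis and Slade \cite{DMPS26} to treat $d>6$. Comparing the two-point function with a Green function of the same total mass is a device from the lace expansion \cite{BCHSS05}. The exploration in Section \ref{s5} is a dynamic block construction in the tradition of \cite{GM90,Pen93,DP99,Hong21}. What we add is an evaluation of the derivative of the susceptibility up to the \emph{square} of the triangle diagram, and a proof that $p_cV$ lies within $O(1/\chi)$ of the point where that diagram stops being small, $\chi$ being the susceptibility at that point.

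\medskip
\noindent{\bf Convention on constants and notation.} Unless stated otherwise, $C,c>0$ and the constants in $O(\cdot)$ depend only on $d$ and may vary between occurrences. We write $|x|$ for the Euclidean norm, $\delta_0$ for the indicator of $\{0\}$, $\la f,h\ra=\sum_xf(x)h(x)$ and $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$. Integrals without limits, and norms of Fourier transforms, refer to normalized Lebesgue measure on $[-\pi,\pi]^d$.

\section{Proof of the asymptotics}

\subsection{The susceptibility as a parameter}

Put $p=1-e^{-\lambda/V}$, and let $\lambda_c$ correspond to $p_c$. The union of independent configurations with parameters $\lambda$ and $\lambda'$ then has parameter $\lambda+\lambda'$. Let $K_x$ be the open cluster of $x$, and
\[\tau(x,y)=\tau(y-x)=\P(x\lr y),\qquad \chi=\sum_x\tau(x).\]
For $A\subset\Z^d$, let $\tau^A(x,y)$ be the probability of an open path from $x$ to $y$ with no vertex, endpoints included, in $A$. The following facts are standard for $\lambda<\lambda_c$; see \cite{AB87,AN84,Gri99}.

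\begin{itemize}
\item $|K_0|$ has an exponential tail, $0\le\hat\tau\le\chi$, and $\chi\uparrow\infty$ as $\lambda\uparrow\lambda_c$.
\item By the BK inequality, for all sets $A,B$,
\begin{equation}\label{eBK}
(\tau^B-\tau^{A\cup B})(x,y)\le\sum_{a\in A}\tau(x,a)\tau(a,y),\qquad \tau\le\delta_0+\lambda D*\tau.
\end{equation}
\item The tree-graph inequality states that
\begin{equation}\label{etree}
\P(x\lr y\lr z)\le\sum_w\tau(w,x)\tau(w,y)\tau(w,z).
\end{equation}
For four points the bound is the analogous sum over the three binary trees with those leaves. In particular,
\begin{equation}\label{epsi}
\psi(y):=\E[|K_0|;\,y\in K_0]\le\chi\,\tau^{*2}(y),\qquad \E|K_0|^2\le\chi^3.
\end{equation}
\item If $F$ is a function of the open graph $K_0$, bounded by a polynomial in $|K_0|$, then Russo's formula reads
\begin{equation}\label{eRusso}
\partial_\lambda\E F=V^{-1}\sum_e\E[F(\omega\cup\{e\})-F(\omega)].
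\end{equation}
\end{itemize}
For the random walk we use
\begin{equation}\label{eRW}
D^{*n}(x)\le CR^{-d}n^{-d/2}\ \ (n\ge1),\qquad 1-\hat D(k)\ge c\min(1,R^2|k|^2),\qquad D\le CD^{*2}.
\end{equation}
The first two bounds are in Section 1.1 of \cite{HS05}. The third holds because two neighbours have at least $cV$ common neighbours.

Set $g=\tau*D*\tau$ and $H(x)=\tau(x)g(x)$, and define the triangle diagrams
\[\Delta_1=(D*\tau^{*3})(0)=\sum_xH(x),\qquad \Delta_2=(D^{*2}*\tau^{*3})(0)=\int\hat D^2\hat\tau^3.\]
Applying \eqref{eRusso} and conditioning on $K_0$ gives $\partial_\lambda\tau=g-J$, where
\begin{equation}\label{eJdef}
J(x)=\sum_{u,v}D(v-u)\,\E\big[1_{\{u\in K_0\}}(\tau-\tau^{K_0})(v,x)\big].
\end{equation}
By \eqref{eBK} and \eqref{etree},
\begin{equation}\label{eJ}
0\le J\le\tau*H*\tau.
\end{equation}
We call $T=\chi^{-2}\sum_xJ(x)$ the \emph{collision term}. It satisfies
\[\partial_\lambda\chi=(1-T)\chi^2>0,\qquad 0\le T\le\Delta_1.\]
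We may therefore use $s=1/\chi\in(0,1]$ as the parameter of the subcritical phase, and
\begin{equation}\label{elam}
\lambda(s)=\int_s^1\frac{dt}{1-T(t)}.
\end{equation}

\subsection{Reduction to two propositions}

Let $G=G_s=\sum_{n\ge0}(1-s)^nD^{*n}$. Then $\hat G=(1-(1-s)\hat D)^{-1}$ and $\hat G(0)=\chi$. Define
\[\Theta(s)=(D*G_s^{*3})(0),\qquad \rho(s)=R^{-d}s^{-\alpha},\qquad
\alpha=\begin{cases}3-d/2,&d\le5,\\ 1/4,&d\ge6.\end{cases}\]
Since $2-d/2\le\alpha-1$, \eqref{eRW} yields a constant $C_0$ such that, for all $s\in(0,1]$,
\begin{equation}\label{eC0}
\int\hat D^2\hat G^3=\sum_{n\ge0}\binom{n+2}{2}(1-s)^nD^{*(n+2)}(0)\le C_0\rho(s),\qquad \Theta(s)\le C\rho(s).
\end{equation}
The first proposition describes the subcritical model while $\rho$ is small.

\begin{proposition}\label{p1}
There is $\rho_0=\rho_0(d)\in(0,1)$ such that, whenever $s\in(0,1]$ and $\rho=\rho(s)\le\rho_0$,
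\[T\le\tfrac1{10},\qquad \Delta_2\le C\rho,\qquad \sum_x|x|^4\tau(x)\le CR^4\chi^3,\qquad \|\hat\tau-\hat G\|_\infty\le C\rho\chi,\]
and
\begin{equation}\label{eT}
|T-\Theta(s)|\le C\rho^2.
\end{equation}
\end{proposition}

The second says that this regime ends very near the critical point.

\begin{proposition}\label{p2}
There are $\rho_1\in(0,\rho_0]$ and $M<\infty$, depending only on $d$, such that the following holds for large $R$. If $s_1$ is defined by $\rho(s_1)=\rho_1$, then
\[\lambda(s_1)\le\lambda_c\le\lambda(s_1)+Ms_1.\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t0} assuming Propositions \ref{p1} and \ref{p2}]
For $s\ge s_1$ we have $(1-T)^{-1}=1+\Theta+O(\rho^2)$. Hence \eqref{elam} and Proposition \ref{p2} give
\begin{equation}\label{emaster}
\lambda_c=1+\int_{s_1}^1\Theta(s)\,ds+O(\varepsilon_R),\qquad \varepsilon_R=s_1+\int_{s_1}^1\rho(s)^2ds.
\end{equation}
In $d=4,5,6$, the number $s_1$ is a constant multiple of $R^{-4}$, $R^{-10}$, $R^{-24}$ respectively. So $\varepsilon_R$ has the order of the error term in \eqref{emain}. Since $-\partial_s\hat G=\hat D\hat G^2$,
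\begin{equation}\label{eint}
\int_s^1\Theta(t)\,dt=\frac12\Big(\int\hat G_s^2-1\Big)=\frac12\sum_{n\ge2}(n+1)(1-s)^nD^{*n}(0).
\end{equation}

{\bf Case $d\ge5$.} Here $\alpha<1$, so $\int_0^{s_1}\Theta\le Cs_1$ by \eqref{eC0}. As $D^{*2}(0)=1/V$, we get
\[\lambda_c=1+\Sigma_R+\frac1{2V}+O(\varepsilon_R).\]
In particular $\lambda_c=1+O(1/V)$. Thus $p_cV=V(1-e^{-\lambda_c/V})=\lambda_c-\frac1{2V}+O(V^{-2})$, which proves \eqref{emain}. Moreover $R^dD^{*(k+1)}(0)\to2^{-d}\P(U_k\in[-1,1]^d)$ for each $k\ge1$. By \eqref{eRW} and dominated convergence, $R^d\Sigma_R\to\widetilde b_d$.

{\bf Case $d=4$.} Take $s=s_1$. From $\hat G=1+(1-s)\hat D\hat G$ and $\int\hat D=0$ we obtain
\[\int\hat G^2-1=(1-s)^2\int\hat D^2(\hat G^2+2\hat G).\]
On $\{|k|>1/R\}$ the function $\hat G$ is bounded, so this region contributes $O(\int\hat D^2)=O(R^{-4})$. Let $\sigma^2=R^2/3+O(R)$ be the variance of one coordinate under $D$, and put $w=s+\sigma^2|k|^2/2$. On $\{|k|\le1/R\}$ we have $1/\hat G=w+O(w^2)$ and $1/\hat G\ge cw$. There the integrand, including the factor $(1-s)^2$, equals $w^{-2}+O(w^{-1})$, and the integral of $w^{-1}$ is $O(R^{-4})$. Therefore
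\[\int\hat G^2-1=\frac{2\pi^2}{(2\pi)^4}\int_0^{1/R}\frac{r^3\,dr}{(s+\sigma^2r^2/2)^2}+O(R^{-4})=\frac{\log(1/s)}{4\pi^2\sigma^4}+O(R^{-4}).\]
Now insert $\log(1/s_1)=4\log R+O(1)$, and use \eqref{emaster}, \eqref{eint} and $p_cV=\lambda_c+O(R^{-4})$.
\end{proof}

\begin{remark}\label{rother}
For $d>6$ we have $\varepsilon_R=O(R^{-2d})$, and the proof above gives \eqref{eHS}. For $d=2,3$ we have $\alpha>1$. Both terms after the $1$ in \eqref{emaster} are then $O(s_1)=O(R^{1-d})$.
\end{remark}

Section \ref{s3} derives Proposition \ref{p1} from a lower bound on $T$, which is proved in Section \ref{s4}. Section \ref{s5} derives Proposition \ref{p2} from two lemmas, proved in Sections \ref{s6} and \ref{s7}.

\section{Comparison with the random walk}\label{s3}

We first record some bounds valid for every $\lambda<\lambda_c$:
\begin{equation}\label{ebasic}
\begin{gathered}
\|g\|_\infty\le\|D*\tau^{*3}\|_\infty\le C\Delta_2,\qquad \|g\|_2^2\le\chi\Delta_2,\\
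\|g\|_3\le C\Delta_2^{2/3},\qquad \tau^{*2}\le\delta_0+2\lambda g.
\end{gathered}
\end{equation}
The first follows from $\tau\ge\delta_0$, $D\le CD^{*2}$ and $\hat D^2\hat\tau^3\ge0$. The second follows from Parseval's identity. For the third, the Hausdorff--Young inequality gives $\|g\|_3\le C\|D*g\|_3\le C\|\hat D^2\hat\tau^2\|_{3/2}$. The last comes from two applications of $\tau\le\delta_0+\lambda D*\tau$. In particular $T\le\Delta_1\le C\Delta_2$. The next lemma shows that the bound $T\le\Delta_1$ is accurate.

\begin{lemma}\label{lT}
If $\lambda<\lambda_c$ and $\lambda\le2$, then $T\ge\Delta_1-C\Delta_2^2$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p1} assuming Lemma \ref{lT}]
Let $\Phi_s=\hat\tau-\hat G_s$. Suppose that $\rho(s)\le\rho_0$ and that
\begin{equation}\label{eboot}
\Delta_2(t)\le2C_0\rho(t),\qquad \|\Phi_t\|_\infty\le\rho(t)^{1/2}/t\qquad\text{for all }t\in[s,1].
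\end{equation}
We will show that both inequalities are then strict at $t=s$, if $\rho_0$ is small. They hold at $t=1$, where $\tau=G=\delta_0$, and all quantities are continuous in $t$. It will follow that \eqref{eboot} holds whenever $\rho(s)\le\rho_0$.

For small $\rho_0$, \eqref{eboot} implies $T\le C\rho\le1/10$ on $[s,1]$. Hence $\lambda\le2$ by \eqref{elam}. We will often use $\int_s^1\rho(t)^a\,dt/t\le\rho(s)^a/(a\alpha)$ for $a>0$. Each estimate below holds at every parameter in $[s,1]$.

{\bf Step 1: Moments.} Let $m_j=\sum_x|x|^j\tau(x)$. For independent symmetric random vectors, second moments add and
\[\E|X+Y|^4\le\E|X|^4+\E|Y|^4+6\,\E|X|^2\,\E|Y|^2.\]
Consequently
\[\sum_x|x|^2g(x)\le2\chi m_2+CR^2\chi^2,\qquad \sum_x|x|^4g(x)\le2\chi m_4+C(m_2+R^2\chi)^2.\]
Also $d\tau/d\chi\le g/((1-T)\chi^2)$, and $m_2=m_4=0$ at $\chi=1$. Thus
\[\frac{d}{d\chi}\frac{m_2}{\chi^2}\le\frac{C\rho}{\chi}\cdot\frac{m_2}{\chi^2}+\frac{CR^2}{\chi^2},\]
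and Gronwall's inequality gives $m_2\le CR^2\chi^2$. Next, $dm_4/d\chi\le\frac{20}9m_4/\chi+CR^4\chi^2$. Since $20/9<3$, we conclude that
\begin{equation}\label{emom}
m_4\le CR^4\chi^3,\qquad \sum_x|x|^2g(x)\le CR^2\chi^3,\qquad \sum_x|x|^4g(x)\le CR^4\chi^4.
\end{equation}
By H\"older's inequality and \eqref{ebasic},
\[\big\||x|^2g\big\|_{3/2}\le\Big(\sum_x|x|^4g(x)\Big)^{1/2}\|g\|_3^{1/2}\le CR^2\chi^2\rho^{1/3}.\]
Integrating $-\partial_s\tau\le\frac{10}{9}g$ over the parameter gives $\||x|^2\tau\|_{3/2}\le CR^2\chi\rho^{1/3}$. Hence
\begin{equation}\label{eH2}
\sum_x|x|^2H(x)\le\big\||x|^2\tau\big\|_{3/2}\|g\|_3\le CR^2\chi\rho.
\end{equation}

{\bf Step 2: The source term.} Write $-\partial_s\tau=g+S$, where $S=(Tg-J)/(1-T)$. The function $S$ is even and $\sum_xS(x)=0$. By \eqref{eJ},
\begin{equation}\label{eS}
|S|\le C(\rho D+H)*\tau^{*2},\qquad \|\rho D+H\|_1\le C\rho.
\end{equation}
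So $\|S\|_1\le C\rho\chi^2$, and Step 1 gives $\sum_x|x|^2|S(x)|\le C\rho R^2\chi^3$. Let $\kappa=1-\hat D(k)\in[0,2]$. Since $\hat S(k)=-\sum_xS(x)(1-\cos k\cdot x)$, the second bound in \eqref{eRW} yields
\begin{equation}\label{eShat}
|\hat S(k)|\le C\rho\chi^2\min(1,\kappa\chi).
\end{equation}
From \eqref{eS} and \eqref{ebasic} we also get
\[\|D*S\|_2^2\le C\rho^3\chi,\qquad \|S\|_2^2\le C\rho^2\chi,\qquad |(D*S)(0)|\le C\rho^2.\]
Introduce the seminorm $\|f\|_*=(\int\hat D^2|f|^3)^{1/3}$. Combining the two $\ell^2$ bounds with $\|\hat S\|_\infty\le C\rho\chi^2$ gives
\begin{equation}\label{eS3}
\|\hat S\|_*\le C\rho^{4/3}\chi,\qquad \|\hat S\|_3\le C\rho\chi.
\end{equation}

{\bf Step 3: Closing the bootstrap.} We have $\Phi_1=0$ and
\begin{equation}\label{eODE}
-\partial_s\Phi=\hat D(2\hat G+\Phi)\Phi+\hat S.
\end{equation}
Treating this as a linear equation with coefficient $\hat D(2\hat G+\Phi)$, we find
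\[\Phi_s=\int_s^1\frac{\hat G_s^2}{\hat G_t^2}\exp\Big(\int_s^t\hat D\,\Phi_r\,dr\Big)\hat S_t\,dt.\]
The exponential is at most $e$, by \eqref{eboot}, if $\rho_0$ is small. Note that
\[\frac1{t+\kappa}\le\hat G_t\le\frac3{t+\kappa},\qquad \hat G_t\le\frac1t.\]
If $t\le\kappa$, then $\hat G_s/\hat G_t\le6$. If $t>\kappa$, then \eqref{eShat} gives
\[\hat G_s^2\hat G_t^{-2}|\hat S_t|\le C\kappa\hat G_s^2\rho(t)/t\le C\hat G_s\rho(t)/t.\]
Therefore
\[|\Phi_s|\le C\rho(s)\hat G_s+C\int_s^1|\hat S_t|\,dt.\]
By \eqref{eC0}, $\|\hat G\|_*\le(C_0\rho)^{1/3}$ and $\|\hat G\|_3\le1+\|\hat G\|_*\le C$. Using \eqref{eShat} and \eqref{eS3}, we arrive at
\begin{equation}\label{ePhi}
\|\Phi\|_\infty\le C\rho\chi,\qquad \|\Phi\|_*\le C\rho^{4/3},\qquad \|\Phi\|_3\le C\rho.
\end{equation}
In particular $\Delta_2^{1/3}=\|\hat\tau\|_*\le(C_0\rho)^{1/3}+C\rho^{4/3}$. For small $\rho_0$, both inequalities in \eqref{eboot} are thus strict. This proves every assertion except \eqref{eT}.

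{\bf Step 4: The collision term.} By Lemma \ref{lT}, it is enough to bound
\[\Delta_1-\Theta=\int\hat D(\hat\tau^3-\hat G^3)=\int\hat D\big[3\Phi+3(\hat G^2-1)\Phi+3\hat G\Phi^2+\Phi^3\big].\]
Since $|\hat G^2-1|\le C|\hat D|\hat G^2$, the last three terms contribute at most
\[C\big(\|\hat G\|_*^2\|\Phi\|_*+\|\hat G\|_3\|\Phi\|_3^2+\|\Phi\|_3^3\big)\le C\rho^2.\]
For the first term, \eqref{eODE} and $\|1\|_*^3=1/V\le\rho$ give
\[\Big|\partial_s\int\hat D\Phi\Big|\le\|1\|_*\,\|\hat\tau+\hat G\|_*\,\|\Phi\|_*+|(D*S)(0)|\le C\rho^2.\]
Integration over $[s,1]$ shows that $|\int\hat D\Phi_s|\le C\rho(s)^2$, and \eqref{eT} follows.
\end{proof}

\section{Lower bound for the collision term}\label{s4}

Lemma \ref{lT} rests on the following reversal of the first inequality in \eqref{eBK}.

\begin{lemma}\label{lcut}
For every finite set $A$ and all $v,x\in\Z^d$,
\begin{align*}
(\tau-\tau^A)(v,x)\ge{}&\sum_{a\in A}\tau(v,a)\tau(a,x)-\sum_{\substack{a,b\in A\\ a\ne b}}\tau(v,a)\tau(a,b)\tau(b,x)\\
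&-\sum_{a\in A}\ \sum_{b\in\Z^d\setminus\{a\}}\P(v\lr a\lr b)\,\tau(a,b)\tau(b,x).
\end{align*}
\end{lemma}

\begin{proof}
Order $A$, and for $a\in A$ let $B=B(a)$ be the set of its predecessors. Then
\[\tau-\tau^A=\sum_{a\in A}(\tau^B-\tau^{B\cup\{a\}}).\]
Let $K'$ be the cluster of $v$ after deleting $B\cup\{a\}$; it is empty if $v$ is deleted. The point $v$ is connected to $x$ off $B$, but not off $B\cup\{a\}$, exactly when $v\lr a$ off $B$ and $a\lr x$ off $B\cup K'$. Reveal $K'$ and all edges touching it. This decides whether $v\lr a$ off $B$, and leaves the other edges independent. By \eqref{eBK},
\begin{align*}
(\tau^B-\tau^{B\cup\{a\}})(v,x)&=\E\big[1_{\{v\lr a\text{ off }B\}}\tau^{B\cup K'}(a,x)\big]\\
&\ge\tau^B(v,a)\tau(a,x)-\tau(v,a)\sum_{b\in B}\tau(a,b)\tau(b,x)\\
&\qquad-\sum_{b\ne a}\P(v\lr a\lr b)\,\tau(a,b)\tau(b,x).
\end{align*}
Insert $\tau^B(v,a)\ge\tau(v,a)-\sum_{b\in B}\tau(v,b)\tau(b,a)$ and sum over $a$. The two sums over $b\in B$ together cover each ordered pair of distinct points of $A$ once.
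\end{proof}

\begin{proof}[Proof of Lemma \ref{lT}]
As $\lambda\le2$, for $a\ne b$ we have $\tau(a,b)\le2(D*\tau)(b-a)$ and $\tau^{*2}(b-a)\le4g(b-a)$. Together with \eqref{etree}, the first of these gives
\begin{align}
\sum_{b:\,b\ne a}\P(v\lr a\lr b)\tau(a,b)&\le2(\tau*H)(a-v),\label{eloop1}\\
\sum_{a:\,a\ne b}\P(v\lr a\lr b)\tau(a,b)&\le2(\tau*H)(b-v).\label{eloop2}
\end{align}

We begin by reversing the first bound in \eqref{epsi}. Conditioning on $K_z$ shows that $\P(0\lr y\lr z)=\E[(\tau-\tau^{K_z})(0,y)]$. Apply Lemma \ref{lcut} with $A=K_z$ and sum over $z$. Here
\[\sum_z\P(a\in K_z)=\chi,\qquad \sum_z\P(a,b\in K_z)=\psi(b-a)\le4\chi g(b-a)\quad(a\ne b).\]
Using \eqref{eloop2} for the last term of the lemma, we obtain
\begin{equation}\label{epsilow}
\chi\big(\tau^{*2}-6\,\tau^{*2}*H\big)\le\psi\le\chi\tau^{*2}.
\end{equation}

Next, sum \eqref{eJdef} over $x$ and translate $u$ to the origin. This gives
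\[\chi^2T=\sum_vD(v)\,\E\Big[|K_0|\sum_x(\tau-\tau^{K_0})(v,x)\Big].\]
Lemma \ref{lcut} with $A=K_0$, and \eqref{eloop1}, yield $\chi T\ge I_1-I_2$, where
\begin{align*}
I_1&=\sum_{v,a}D(v)\psi(a)\,(\tau-2\tau*H)(a-v),\\
I_2&=2\sum_{a,b}(D*\tau)(a)\,(D*\tau)(b-a)\,\E[|K_0|;\,a,b\in K_0].
\end{align*}
By \eqref{epsilow} and \eqref{ebasic},
\[I_1/\chi\ge\Delta_1-8(D*\tau^{*3}*H)(0)\ge\Delta_1-C\Delta_2^2.\]
The four-point tree-graph inequality bounds $\chi^{-1}\E[|K_0|;\,a,b\in K_0]$ by
\[\sum_w\big[\tau^{*2}(w)\tau(a-w)\tau(b-w)+\tau(w)\tau^{*2}(a-w)\tau(b-w)+\tau(w)\tau(a-w)\tau^{*2}(b-w)\big].\]
Put $y=a-w$ and sum over $w$ and $b$. The first and third terms give the same expression, so
\[I_2/\chi\le4\sum_y(D*\tau^{*3})(y)H(y)+2\sum_yg(y)^2\tau^{*2}(y).\]
By \eqref{ebasic}, the right side is at most $C\Delta_2\Delta_1+2g(0)^2+8\|g\|_3^3\le C\Delta_2^2$.
\end{proof}

\section{Percolation after sprinkling}\label{s5}

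We now turn to Proposition \ref{p2}, in which only the upper bound needs proof. The constant $\rho_1\le\rho_0$ will be chosen small, and then $R$ large in terms of $\rho_1$. From here on $s=s_1$, so that $\chi=1/s_1\to\infty$ as $R\to\infty$. Set
\[L=\lceil R\sqrt\chi\,\rceil,\qquad N=\lceil\chi^2\rceil.\]
These are the typical diameter and volume of a large cluster. For $z\in\Z^2$ and a constant $r$, define subsets of $\Z^d$ by
\[B_z=L(z_1,z_2,0,\dots,0)+\{0,\dots,L-1\}^d,\qquad \Lambda_z=\{x:\operatorname{dist}_\infty(x,B_z)\le(r+1)L\}.\]
Write $\tau_\Lambda=\tau^{\Z^d\setminus\Lambda}$, and let $e_1,e_2$ be the unit vectors of $\Z^2$.

\begin{lemma}\label{lspread}
There are $c_1,r>0$, depending only on $d$, such that the following holds if $\rho_1$ is small and $R$ is large. For all $z\in\Z^2$, $i\in\{1,2\}$ and $y$ with $\operatorname{dist}_\infty(y,B_z)\le R$,
\[\sum_{x\in B_{z+e_i}}\tau_{\Lambda_z}(y,x)\ge c_1\chi.\]
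\end{lemma}

Fix this $r$. We measure how much an explored set obstructs later growth by an energy. Let $Q=D^{*2}*\tau$, and for a finite set $A$ put
\[\|A\|=\la1_A,Q*1_A\ra^{1/2}.\]
Since $Q\ge0$ and $\hat Q\ge0$, this quantity is increasing in $A$ and satisfies $\|A\cup A'\|\le\|A\|+\|A'\|$. Also $\|\{x\}\|^2=Q(0)\le\min(1,\Delta_2)$.

Let $\omega$ and $\omega'$ be independent configurations with parameters $\lambda(s_1)$ and $M/\chi$. Suppose that $W\subset A\subset\Lambda_z$. Call $y\in\Lambda_z\setminus A$ a \emph{seed} if an edge of $\omega'$ joins it to $W$. Let $X=X(z,W,A)$ be the set of vertices connected to a seed by an $\omega$-open path in $\Lambda_z\setminus A$.

\begin{lemma}\label{lstep}
For each $q<1$ there are $M\ge1$ and $\eta>0$, depending only on $d$ and $q$, with the following property. Let $\gamma>0$, let $\rho_1$ be small in terms of $d,q,\gamma$, and let $R$ be large. If $W\subset A\subset\Lambda_z$, $W\subset B_z$, $|W|=N$ and $\|A\|\le\eta\chi$, then
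\begin{equation}\label{egood}
\P\big(\|X\|\le\gamma\chi,\ |X\cap B_{z+e_1}|\ge N,\ |X\cap B_{z+e_2}|\ge N\big)\ge q.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p2} assuming Lemma \ref{lstep}]
Choose $q<1$ so that oriented site percolation on $\Z_+^2$ with parameter $q$ survives with positive probability \cite{Dur84}. Take $M$ and $\eta$ from Lemma \ref{lstep}. For each $z$, at most $n_0=n_0(d)$ of the sets $\Lambda_{z'}$ meet $\Lambda_z$, counting $\Lambda_z$ itself. Put $\gamma=\eta/(2n_0)$.

We need a starting set. We have $\chi^3/L^d\le R^{-d}\chi^{3-d/2}\le\rho_1$, and in particular $N\le|B_0|$. For a uniformly chosen $N$-element subset of $B_0$, the expected value of $\|\cdot\|^2$ is at most
\[NQ(0)+N^2\chi/L^d\le C\rho_1\chi^2.\]
So for small $\rho_1$ we can fix $W_0\subset B_0$ with $|W_0|=N$ and $\|W_0\|\le2\gamma\chi$.

We grow an explored set $\mathcal A$, starting from $\mathcal A=W_0$. Certain sites $z\in\Z_+^2$ will be \emph{active}, and each active site carries a set $W_z\subset\mathcal A\cap B_z$ of size $N$. At first only $0$ is active. Active sites are processed once each, in order of increasing $z_1+z_2$.

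To process $z$, put $A=\mathcal A\cap\Lambda_z$ and start with $X_z=\emptyset$. One at a time, test the $\omega'$-edges from $W_z$, and the $\omega$-edges from $X_z$, that lead to $\Lambda_z\setminus(A\cup X_z)$. Whenever a tested edge is open, add its far endpoint to $X_z$. Stop when no such edge is untested, or as soon as $\|X_z\|>\gamma\chi$. Then add $X_z$ to $\mathcal A$. If $|X_z\cap B_{z+e_i}|\ge N$ for both $i$, call $z$ \emph{successful}. In that case activate each $z+e_i$ that is not yet active, with $N$ points of $X_z\cap B_{z+e_i}$ as $W_{z+e_i}$.

The stopping rule guarantees $\|X_z\|\le\gamma\chi+1\le2\gamma\chi$, whether or not $z$ is successful. When $z$ is processed, $A$ is covered by $W_0$ and at most $n_0-1$ earlier sets $X_{z'}$. Hence
\[\|A\|\le2n_0\gamma\chi=\eta\chi.\]
Every $\omega$-edge tested earlier has an endpoint in $\mathcal A$. Every $\omega'$-edge tested earlier has an endpoint in some $W_{z'}\subset\mathcal A\setminus B_z$. So the edges that determine $X(z,W_z,A)$ are untested, and Lemma \ref{lstep} applies conditionally on the past. On the event in \eqref{egood} the procedure is not stopped early, so $X_z=X(z,W_z,A)$ and $z$ is successful.

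Each processed site is thus successful with conditional probability at least $q$. The set of active sites therefore stochastically dominates the cluster of the origin in oriented site percolation with parameter $q$. With positive probability $\mathcal A$ is infinite. All its points are connected to the finite set $W_0$ in $\omega\cup\omega'$, which has parameter $\lambda(s_1)+Ms_1$. Hence this parameter is at least $\lambda_c$.
\end{proof}

\section{Proof of Lemma \ref{lspread}}\label{s6}

We first ignore the restriction to $\Lambda_z$. Let $I=\{0,\dots,\lfloor L/2\rfloor-1\}^d$ and $\phi=|I|^{-1}1_I*1_I$. Then $0\le\phi\le1_{B_0}$ and $\int|\hat\phi|=1$. For large $L$, also $\phi\ge3^{-d}$ on $[L/4,3L/4]^d$. Define $b$ by $B_{z+e_i}=b+B_0$, so that $|y-b|\le CL$.

Let $(Z_n)$ be the random walk with step distribution $D$. For $\chi\le n\le2\chi$, the vector $Z_n/L$ is a sum of independent centred terms of size $O(\chi^{-1/2})$. Its covariance is the identity times a factor in $[c,C]$. By the Lindeberg central limit theorem, for large $R$,
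\[\sum_xG(x-y)\phi(x-b)\ge3^{-d}\sum_{\chi\le n\le2\chi}(1-s)^n\,\P\big(y-b+Z_n\in[L/4,3L/4]^d\big)\ge3c_1\chi,\]
with $c_1=c_1(d)>0$. Replacing $G$ by $\tau$ changes the left side by at most $\|\hat\tau-\hat G\|_\infty\int|\hat\phi|\le C\rho_1\chi$. For small $\rho_1$ we conclude that
\begin{equation}\label{efree}
\sum_{x\in B_{z+e_i}}\tau(y,x)\ge2c_1\chi.
\end{equation}

To restrict the paths, define for $x\in K_v$
\[\ell(v,x)=\min_\pi\max_{w\in\pi}|w-v|,\]
where $\pi$ runs over open paths from $v$ to $x$. Let $F=\sum_{x\in K_0}\ell(0,x)^4$ and $m=\E F$, considered at all parameters in $[s_1,1]$. Opening an edge can increase $F$ only if the edge joins some $u\in K_0$ to some $v\notin K_0$. The increase is then at most
\[\sum_{x\in K_v}\big[\ell(0,u)^4+(|v|+\ell(v,x))^4\big]\le\sum_{x\in K_v}\big[\ell(0,u)^4+C|v|^4+\tfrac54\ell(v,x)^4\big].\]
Apply \eqref{eRusso}, conditioning on $K_0$ for the first two terms and on $K_v$ for the third. With the fourth moment bound of Proposition \ref{p1}, this gives
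\[\partial_\lambda m\le\tfrac94\chi m+CR^4\chi^4.\]
Since $T\le1/10$, we get $dm/d\chi\le\frac52m/\chi+CR^4\chi^2$. As $m=0$ at $\chi=1$ and $5/2<3$, it follows that $m\le CR^4\chi^3$.

Return to $s=s_1$. The set $\Lambda_z$ contains the ball of radius $rL$ around $y$, so
\[\sum_x(\tau-\tau_{\Lambda_z})(y,x)\le\frac{m}{(rL)^4}\le\frac{C\chi}{r^4}.\]
Choose $r$ so that this is at most $c_1\chi$, and subtract from \eqref{efree}. \qed

\section{Proof of Lemma \ref{lstep}}\label{s7}

Put $\Lambda'=\Lambda_z\setminus A$ and $\nu=(M/\chi)D*1_W$, so that
\[M\chi\le\|\nu\|_1\le2M\chi.\]
The points $y\in\Lambda'$ are seeds independently of each other and of $\omega$, with probabilities $1-e^{-\nu(y)}\le\nu(y)$. Let $B$ be $B_{z+e_1}$ or $B_{z+e_2}$.

{\bf First moment.} Let $\mathcal C$ be the $\omega$-cluster of $x$ in $\Lambda'$, empty if $x\notin\Lambda'$. Given $\omega$, the probability that $x\in X$ is $1-e^{-\nu(\mathcal C)}\ge\nu(\mathcal C)-\nu(\mathcal C)^2/2$. Summing over $x\in B$ gives
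\[\E|X\cap B|\ge\sum_y\nu(y)\sum_{x\in B}\tau_{\Lambda'}(y,x)-\tfrac12\la\nu,\psi*\nu\ra.\]
By \eqref{eBK} and Lemma \ref{lspread}, the first term is at least $c_1\chi\|\nu\|_1-\chi\la\nu,\tau*1_A\ra$. Both losses are controlled by the energy of $A$. Indeed, $D*\tau\le CQ$ and $W\subset A$ give
\[\chi\la\nu,\tau*1_A\ra=M\la1_W,D*\tau*1_A\ra\le CM\|A\|^2,\]
while \eqref{epsi} and $0\le\hat\tau\le\chi$ give
\[\la\nu,\psi*\nu\ra\le\chi\la\nu,\tau^{*2}*\nu\ra\le\chi^2\la\nu,\tau*\nu\ra=M^2\|W\|^2\le M^2\|A\|^2.\]
Hence, if $\eta$ is small in terms of $M$,
\begin{equation}\label{emean}
\E|X\cap B|\ge c_1M\chi^2-CM^2\eta^2\chi^2\ge\tfrac12c_1M\chi^2.
\end{equation}

{\bf Second moment.} Suppose that $x,x'\in X$. Either they lie in one $\omega$-cluster of $\Lambda'$ together with a seed, or the events $\{x\in X\}$ and $\{x'\in X\}$ occur disjointly. The BK inequality, applied to the edges of $\omega$ and the seed indicators, gives
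\begin{equation}\label{etwo}
\P(x,x'\in X)\le\P(x\in X)\P(x'\in X)+\sum_y\nu(y)\,\P(y\lr x\lr x').
\end{equation}
By \eqref{epsi}, $\operatorname{Var}|X\cap B|\le\|\nu\|_1\chi^3\le2M\chi^4$. If $M\ge8/c_1$, then $N\le c_1M\chi^2/4$. Chebyshev's inequality and \eqref{emean} then yield
\begin{equation}\label{efail1}
\P(|X\cap B|<N)\le\frac{32}{c_1^2M}.
\end{equation}

{\bf Energy.} Multiply \eqref{etwo} by $Q(x-x')$ and sum over $x$ and $x'$. Use $\P(x\in X)\le(\tau*\nu)(x)$, \eqref{etree} and $\|\tau*Q*\tau\|_\infty=\Delta_2$ to obtain
\[\E\|X\|^2\le\big(\|\nu\|_1^2+\chi\|\nu\|_1\big)\Delta_2\le CM^2\rho_1\chi^2.\]
By Markov's inequality,
\begin{equation}\label{efail2}
\P(\|X\|>\gamma\chi)\le CM^2\rho_1/\gamma^2.
\end{equation}

Choose $M\ge\max(1,8/c_1)$ so that the bound in \eqref{efail1} is at most $(1-q)/3$. Then choose $\eta$ so that \eqref{emean} holds. Finally, given $\gamma$, choose $\rho_1$ so that Lemma \ref{lspread} applies and the bound in \eqref{efail2} is at most $(1-q)/3$. A union bound gives \eqref{egood}. \qed

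\end{document}
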